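\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\arcosh}{\operatorname{arcosh}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\pv}{\operatorname{p.v.}}

\title[The Gelfand problem on an annulus]{Classification of solutions to the Gelfand problem on an annulus: the $W$-invariant and regular polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all solutions of $\Delta v+\lambda|\xi|^{2\alpha}e^v=0$ with zero boundary values on an arbitrary planar annulus. For each integer $m\ge1$ there is an explicit threshold $\lambda_m$. Up to rotation, exactly one solution has minimal angular period $2\pi/m$ when $\lambda<\lambda_m$, and none does otherwise. These solutions are given by elliptic functions. This yields the exact number of solutions for every $\lambda$. For $\alpha=0$ it also shows that any finite blowup set is a regular polygon, as Grossi and Takahashi proved for two points. The proof evaluates the holomorphic $W$-invariant on the two boundary circles. Comparing its mean values gives only the Pohozaev identity. Comparing the associated Hill equations for all values of a spectral parameter forces the invariant to be constant or a one-gap Lam\'e potential.
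\end{abstract}
\maketitle

\section{Introduction and main results}

Solutions of the Gelfand problem on a disk are radial \cite{GNN} and explicit. On an annulus the symmetry breaks, and the solution set has been known only in parts. In this paper we determine the whole set. The proof adapts the comparison of $W$-invariants on two circles that Nie \cite{Nie} used to classify the blowup masses of Toda systems.

Fix $0<a<1$ and $\alpha\in\R$, and let $\Omega=\{\xi\in\C:a<|\xi|<1\}$. For $\lambda>0$ we consider solutions $v\in C^2(\Omega)\cap C(\overline\Omega)$ of
\begin{equation}\label{eq:gelfand}
 \Delta v+\lambda|\xi|^{2\alpha}e^v=0\quad\text{in }\Omega,\qquad v=0\quad\text{on }\p\Omega.
\end{equation}
The classical case is $\alpha=0$. We assume no symmetry and no mass bound. Write $\xi=e^{iw}$ with $w=x+iy$, and put
\[
 h=\log\frac1a,\qquad k_0=\sqrt{\lambda/8},\qquad k_1=a^{1+\alpha}k_0.
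\]
Then $u=v-2(1+\alpha)y+\log(\lambda/8)$ is $2\pi$-periodic in $x$, and \eqref{eq:gelfand} becomes
\begin{equation}\label{eq:strip}
 \Delta u+8e^u=0\quad(0<y<h),\qquad e^u=k_j^2\quad\text{on }\Gamma_j=\{y=y_j\},
\end{equation}
where $y_0=0$ and $y_1=h$. By elliptic regularity, $u$ is real analytic on the closed strip.

For $\alpha=0$, Lin \cite{Lin} and Nagasaki--Suzuki \cite{NS1} described the radial solutions and found nonradial ones with each rotational symmetry. Dancer \cite{Dancer} studied the bifurcating continua globally, and Kan \cite{Kan} studied the solution set when the hole is small. Bartolucci--Lin \cite{BL} proved uniqueness for prescribed mass at most $8\pi$. Sequences with $\lambda\to0$ and bounded mass blow up at finitely many points \cite{NS2}, and every number of points occurs \cite{DKM}. Chen--Lin \cite{CL} studied the symmetry of such sequences. Grossi--Takahashi \cite{GT} proved that two blowup points are antipodal, and left open whether three or more must form a regular polygon. To our knowledge, it has also remained open whether the branches fold or bifurcate again, and whether there are solutions off these branches.

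To state the results, define for $\kappa\ge\max(k_0,k_1)$
\begin{equation}\label{eq:phi}
 \varphi(\kappa)=\arcosh\frac{\kappa}{k_0}+\arcosh\frac{\kappa}{k_1}-2h\kappa.
\end{equation}
This function is strictly concave. Its maximum is strictly decreasing in $\lambda$ and vanishes at one value $\lambda^*$. For $\lambda<\lambda^*$, let $\kappa_*$ be the largest zero of $\varphi$, and let $m_*=m_*(\lambda)$ be the positive solution of
\begin{equation}\label{eq:mstar}
 \sum_{j=0}^1\artanh\frac{m_*}{2\sqrt{\kappa_*^2-k_j^2}}=m_*h.
\end{equation}
We check in Section~\ref{sec:main} that $m_*$ is a decreasing bijection from $(0,\lambda^*)$ onto $(0,\infty)$. Define $\lambda_m$ by $m_*(\lambda_m)=m$.

\begin{theorem}\label{thm:main}
Let $0<a<1$ and $\alpha\in\R$.
\begin{enumerate}
\item Problem \eqref{eq:gelfand} has no solution for $\lambda>\lambda^*$ and exactly one for $\lambda=\lambda^*$. For $\lambda<\lambda^*$ it has exactly two radial solutions.
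\item Let $m\ge1$ be an integer. A solution with minimal angular period $2\pi/m$ exists if and only if $\lambda<\lambda_m$. It is unique up to rotation.
\item After a rotation, this solution $v_{m,\lambda}$ is given by \eqref{eq:Y} and \eqref{eq:choice}. It depends analytically on $\lambda$. On each circle in $\Omega$ centered at zero, it is even in the angle $x$ and strictly decreasing for $0<x<\pi/m$.
\end{enumerate}
Thus for $\lambda<\lambda^*$ there are exactly $\lceil m_*(\lambda)\rceil+1$ solutions up to rotation.
\end{theorem}

\begin{corollary}\label{cor:polygon}
Let $\alpha=0$. Let $v_n$ solve \eqref{eq:gelfand} with $\lambda=\lambda^{(n)}\to0$, and suppose that $\lambda^{(n)}\int_\Omega e^{v_n}$ is bounded and $\max v_n\to\infty$. Along a subsequence, $v_n$ is a rotation of $v_{m,\lambda^{(n)}}$ for a fixed $m$, and the blowup set consists of $m$ equally spaced points on a circle centered at zero.
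\end{corollary}

The proof has two main steps. Put
\begin{equation}\label{eq:Q}
 Y=e^{-u/2},\qquad Q=\frac{Y_{ww}}Y=\frac14u_w^2-\frac12u_{ww}.
\end{equation}
Up to sign, $Q$ is the $W$-invariant of type $A_1$. It is a multiple of the Schwarzian derivative of the developing map, and it is holomorphic.

In \cite{Nie}, the invariants are evaluated at a singular source and on a surrounding circle. The quadratic comparison is the Pohozaev identity, and the full comparison gives an exact classification. We follow that plan with the two boundary circles. In rank one there is only one invariant, so we obtain the further constraints from the equations $\psi''=(Q-E)\psi$, $E\in\C$.

\begin{proposition}[Rigidity of the invariant]\label{prop:gap}
If a periodic solution of \eqref{eq:strip} depends on $x$, then
\[
 Q(w)=2\wp(w-w_0)+C,
\]
where $w_0\in\C$, $C\in\R$, and $\wp$ is a possibly degenerate Weierstrass function with real invariants.
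\end{proposition}

The problem is then finite dimensional. Given $A=(A_1,A_2,A_3)$ with $0<A_1<A_2<A_3$, put $C=-\frac13\sum_iA_i$. Let $\wp$ be the Weierstrass function whose half-period values are $A_i+C$. Its period lattice is $2T\Z+iH\Z$ with $T,H>0$. Set
\begin{equation}\label{eq:qI}
 q(s)=\wp(is)-C,\qquad I(r)=\pv\int_0^r\frac{ds}{q(s)}.
\end{equation}
Let $\cC$ be the set of all $(A,r_0,r_1)$ with $0<r_j<H$ and
\begin{equation}\label{eq:C}
 q(r_0)=k_0^2,\qquad q(r_1)=k_1^2,\qquad r_0+r_1=2h,\qquad I(r_0)+I(r_1)=0.
\end{equation}

\begin{proposition}[Parameters and periods]\label{prop:period}\leavevmode
\begin{enumerate}
\item\label{part:param} The nonradial solutions of \eqref{eq:gelfand} with minimal angular period $2\pi/m$, taken up to rotation, correspond bijectively to the points of $\cC$ with $T=\pi/m$.
\item\label{part:period} The set $\cC$ is empty for $\lambda\ge\lambda^*$. For $\lambda<\lambda^*$ it is a curve, and $T$ maps it diffeomorphically onto $(\pi/m_*,\infty)$.
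\end{enumerate}
\end{proposition}

Several ingredients have earlier sources. The Schwarzian was used for the Gelfand problem in \cite{NS2}. The boundary reflections below are Darboux transformations, and obtaining a finite spectral curve from two commuting operators is Hitchin's idea for harmonic tori \cite{Hitchin}. The link between one gap and Lam\'e's equation goes back to Hochstadt \cite{Hochstadt}. With one boundary circle, the boundary relation \eqref{eq:miura} is the steady Benjamin--Ono equation, solved by Amick--Toland \cite{AT}. The positivity in Lemma~\ref{lem:phase} was suggested by the self-adjoint Lax operator of that equation \cite{GK}.

Section~\ref{sec:two} proves Proposition~\ref{prop:gap}. Section~\ref{sec:elliptic} proves Proposition~\ref{prop:period}, the theorem and the corollary. Section~\ref{sec:examples} discusses the Pohozaev identity, the thresholds and the ends of the branches.

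\section{The two boundary evaluations}\label{sec:two}

Fix a periodic solution $u$ of \eqref{eq:strip}. Each boundary line defines an antilinear operator on the solutions of Hill's equation. We count the zeros of the discriminant of the product of these two operators. All but three of the zeros will be located at points where the product is scalar.

\subsection{The invariant and the reflections}
In terms of $Y$, the equation reads
\begin{equation}\label{eq:YY}
 YY_{w\bar w}-Y_wY_{\bar w}=1.
\end{equation}
Differentiating in $w$ gives $\p_{\bar w}Q=0$. Thus $Q$ is holomorphic and $2\pi$-periodic near the closed strip.

Put $P_j(x)=\frac14u_y(x,y_j)$. On $\Gamma_j$ we have $u_w=-2iP_j$ and $u_{ww}=\p_xu_w-u_{w\bar w}=-2iP_j'+2k_j^2$. Therefore
\begin{equation}\label{eq:miura}
 Q=-P_j^2+iP_j'-k_j^2\quad\text{on }\Gamma_j,\qquad P_j\text{ real}.
\end{equation}
If $Q$ is constant, then $P_0'$ is constant, so the periodic function $P_0$ is constant. The Cauchy data of $u$ on $\Gamma_0$ are then constant, and $u$ is independent of $x$ by analyticity.

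Let $\cS_E$ be the two-dimensional space of holomorphic solutions of
\[
 \psi''=(Q-E)\psi
\]
on the closed strip. Let $M\psi=\psi(\cdot+2\pi)$ be the monodromy. By \eqref{eq:miura}, on $\Gamma_j$ the equation factors as
\begin{equation}\label{eq:factor}
 (\p_x+iP_j)(\p_x-iP_j)\psi=-(E+k_j^2)\psi.
\end{equation}
If $\psi$ solves \eqref{eq:factor}, then $\overline{\psi'-iP_j\psi}$ solves it with $\bar E$ in place of $E$. So we can define an antilinear map $J_j:\cS_E\to\cS_{\bar E}$ by
\[
 J_j\psi=\overline{\psi'-iP_j\psi}\quad\text{on }\Gamma_j.
\]
The product $R(E)=-J_0J_1$ is a linear operator on $\cS_E$. Its matrix in the coordinates $(\psi,\psi')$ at any point is entire in $E$.

\begin{lemma}\label{lem:reflect}
The maps $J_j$ commute with $M$. On $\cS_E$,
\[
 J_j^2=-(E+k_j^2),\qquad \det R(E)=(E+k_0^2)(E+k_1^2).
\]
Moreover, $R(0)$ is the scalar $k_0k_1$.
\end{lemma}

\begin{proof}
The first claim follows from the periodicity of $P_j$. Use the coordinates $(X_1,X_2)=(\psi,\psi'-iP_j\psi)$ at a point of $\Gamma_j$. By \eqref{eq:factor}, $J_j$ sends $(X_1,X_2)$ to the complex conjugate of $(X_2,-(E+k_j^2)X_1)$. The determinant in these coordinates is the Wronskian, which is constant on the strip. This gives both formulas.

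For $\psi\in\cS_0$, put $\chi=Y\psi'-Y_w\psi$. Then $\chi_w=0$ by \eqref{eq:Q}, so $\bar\chi$ is holomorphic. On $\Gamma_j$ we have $Y=1/k_j$ and $Y_w=iP_j/k_j$. Hence $J_j\psi=k_j\bar\chi$ on $\Gamma_j$, and thus on the whole strip. So $J_1=(k_1/k_0)J_0$ on $\cS_0$, and $R(0)=-(k_1/k_0)J_0^2=k_0k_1$.
\end{proof}

\subsection{A phase bound}
\begin{lemma}\label{lem:phase}
There are $E_0<0$ and a continuous function $\vartheta:(-\infty,E_0)\to\R$ with the following properties.
\begin{enumerate}
\item For $E<E_0$, the operator $R(E)$ is diagonalizable with eigenvalues $-\sqrt{\det R(E)}\,e^{\pm i\vartheta(E)}$, and $\det R(E)>0$.
\item $\vartheta(-t^2)=2ht+o(1)$ as $t\to\infty$.
\item $\limsup_{E\uparrow E_0}\vartheta(E)\le\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real $E\ne-k_0^2$, the antilinear bijection $J_0$ commutes with $M$. So $\tr M$ is real on the real axis.

Let $E=-t^2$ with $t$ large. By contraction, the equation
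\[
 g(w)=-\int_0^\infty e^{-2ts}(Q-g^2)(w+s)\,ds
\]
has a holomorphic periodic solution $g=O(1/t)$ on the strip. It satisfies $g'-2tg+g^2=Q$, so $\psi'/\psi=-t+g$ defines a solution $\psi\in\cS_E$. In particular $\tr M>2$ for large $t$.

Let $(-\infty,E_0)$ be the maximal interval of this form on which $\tr M>2$. There we write $\tr M=2\cosh2\pi\gamma$ with $\gamma>0$. The eigenline of $M$ for $e^{-2\pi\gamma}$ is spanned by a solution $\psi=e^{-\gamma w}f$ with $f$ periodic. Both reflections preserve this line, so $J_j\psi=c_j\psi$ for some $c_j\in\C$. In terms of $f$, this says
\begin{equation}\label{eq:f}
 f'-(\gamma+iP_j)f=d_j\bar f\quad\text{on }\Gamma_j,\qquad d_j=\bar c_je^{2i\gamma y_j}.
\end{equation}
By Cauchy's theorem, $K=\int_0^{2\pi}f(x+iy)^2\,dx$ does not depend on $y$. Multiply \eqref{eq:f} by $\bar f$, integrate over a period, and take real parts:
\[
 \re(d_j\bar K)=-\gamma\int_0^{2\pi}|f(x+iy_j)|^2\,dx<0,\qquad j=0,1.
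\]
Thus $d_0\bar K$ and $d_1\bar K$ lie in the same open half-plane, and $d_1/d_0\notin(-\infty,0]$. This ratio does not depend on the normalization of $\psi$. It therefore has an argument $\theta(E)\in(-\pi,\pi)$ that is continuous in $E$. Put
\[
 \vartheta=2h\gamma-\theta.
\]

By Lemma~\ref{lem:reflect}, $-(E+k_j^2)=|c_j|^2>0$. Hence $E_0\le-k_j^2<0$ and $\det R=|c_0c_1|^2$. Also
\[
 R\psi=-c_0\bar c_1\psi=-|c_0c_1|e^{-i\vartheta}\psi.
\]
Since $R$ commutes with $M$, which has distinct eigenvalues, (1) follows.

For $E=-t^2$ with $t\to\infty$, we have $\gamma=t+O(1/t)$ and $f'/f=O(1/t)$. We may normalize $f=1+O(1/t)$. Then \eqref{eq:f} gives $d_j=-t+O(1)$, so $\theta\to0$. This proves (2). Finally, $\gamma\to0$ as $E\uparrow E_0$, and $|\theta|<\pi$. This proves (3).
\end{proof}

\subsection{Counting the zeros of the discriminant}
\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Put $D(E)=(\tr R)^2-4\det R$. Let $B(x,E)$ be the upper right entry of $R(E)$ in the coordinates $(\psi,\psi')$ at $x\in\Gamma_0$. Thus $R\psi=B_0\psi+B\psi'$ on $\Gamma_0$, for some function $B_0$. Since $R\psi\in\cS_E$ for all $\psi\in\cS_E$, we get $2B_0'+B''=0$, and then
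\begin{equation}\label{eq:B}
 B'''=4(Q-E)B'+2Q'B,\qquad D=B'^2-2BB''+4(Q-E)B^2.
\end{equation}

\emph{Step 1: the total count.}
Write $E=\rho^2$ with $|\rho|\ge1$. Use the coordinates $(\psi,\psi'/\rho)$ on $\cS_E$ and $(\psi,\psi'/\bar\rho)$ on $\cS_{\bar E}$. We compare with the free case $Q=P_j=k_j=0$, where $R\psi=E\psi(\cdot+2ih)$.

By variation of constants, transport along a vertical segment between $\Gamma_0$ and $\Gamma_1$ differs from the free transport by $O(|\rho|^{-1}e^{h|\re\rho|})$. At a point of $\Gamma_j$, the matrix of $J_j$ has size $O(|\rho|)$ and differs from the free one by $O(1)$. The operator $R$ is a product of two reflections and two transports. So it differs from the free operator by $O(|\rho|e^{2h|\re\rho|})$. Consequently
\begin{equation}\label{eq:asymp}
 D=4E^2\sinh^2(2h\rho)+O(|\rho|^3e^{4h|\re\rho|}),\qquad B=O(|\rho|e^{2h|\re\rho|}).
\end{equation}
On the circles $|\rho|=\rho_N:=(N+\frac12)\pi/(2h)$, we have $|\sinh 2h\rho|\ge ce^{2h|\re\rho|}$ with $c>0$ independent of $N$. By Rouch\'e's theorem, for large $N$ the function $D$ has exactly $2N+3$ zeros in $|E|<\rho_N^2$, counted with multiplicity.

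\emph{Step 2: the scalar points.}
At a point where $R$ is scalar, $B(x,\cdot)$ vanishes for every $x$, and $D$ vanishes to order at least two. The origin is such a point by Lemma~\ref{lem:reflect}.

For each integer $n\ge2$, let $E_n$ be the largest $E<E_0$ with $\vartheta(E)=n\pi$. By Lemma~\ref{lem:phase}, this point exists, $R(E_n)$ is scalar, and $|E_n|<\rho_N^2$ when $n\le N$ and $N$ is large. The distinct points $0,E_2,\dots,E_N$ thus account for $2N$ of the $2N+3$ zeros.

The entire function $D$ has order $1/2$. Hadamard's theorem gives
\[
 D=\beta^2\Pi,\qquad \beta(E)=E\prod_{n\ge2}(1-E/E_n),
\]
where $\Pi$ is a nonzero polynomial of degree at most three. By Lemma~\ref{lem:phase}(1), $D$ is real on $(-\infty,E_0)$. So $\Pi$ has real coefficients.

\emph{Step 3: the differential equation for $Q$.}
The function $B/\beta$ is entire in $E$. On the circles $|\rho|=\rho_N$, the estimates \eqref{eq:asymp} give
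\[
 |B/\beta|^2=|B|^2|\Pi|/|D|=O(|E|^2).
\]
Hence $B/\beta=b_0(x)E+b_1(x)$. This function is not identically zero, by the second equation of \eqref{eq:B}. Comparing powers of $E$ in the first equation gives
\[
 b_0'=0,\qquad 2b_1'=b_0Q',\qquad b_1'''=4Qb_1'+2Q'b_1.
\]
If $b_0=0$, then $Q$ is constant and $u$ is independent of $x$. Otherwise $b_1=\frac12b_0(Q-3C)$ for a constant $C$, and $V=(Q-C)/2$ satisfies $V'''=12VV'$. Integrating twice gives $V'^2=4V^3-g_2V-g_3$. As $V$ is not constant, $V=\wp(w-w_0)$.

Now $B/\beta=b_0(V-X)$ with $X=C-E$. The second equation of \eqref{eq:B} becomes
\[
 \Pi(E)=b_0^2(4X^3-g_2X-g_3).
\]
Since $\Pi$ has real coefficients, $C$, $g_2$ and $g_3$ are real.
\end{proof}

\section{Elliptic solutions and their periods}\label{sec:elliptic}

\subsection{The explicit solutions}
We use the Weierstrass functions $\wp,\zeta,\sigma$, their addition formulas, and Hermite's solution of Lam\'e's equation; see \cite[Chapters XX and XXIII]{WW}. In this subsection $\wp$ has real invariants and a real period, and may be degenerate. We take $C\in\R$ and write
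\[
 Q=2\wp(z)+C,\qquad z=x+i\eta.
\]
Define $q$ and $I$ by \eqref{eq:qI}. The function $q$ is real and even on $\R$. Between consecutive poles it rises from $-\infty$ to a single maximum and falls back. In the degenerate case its only real pole is $0$, and it increases on $(0,\infty)$.

\begin{lemma}\label{lem:line}
Suppose that $Q=-P^2+iP'-k^2$ on a horizontal line of height $\eta$ without poles, where $P$ is real and $k$ is a real constant. Then $k^2=q(2\eta)$, and $P$ is uniquely determined.
\end{lemma}

\begin{proof}
Taking imaginary and real parts gives
\[
 iP'=\wp(x+i\eta)-\wp(x-i\eta),\qquad -P^2=\wp(x+i\eta)+\wp(x-i\eta)+C+k^2.
\]
The number $2i\eta$ is not a period, since otherwise $P$ and $Q$ would be constant. The first equation gives $iP=c-\zeta(x+i\eta)+\zeta(x-i\eta)$ for some constant $c$. Insert this in the second equation and expand at $x=-i\eta$. The simple pole gives $c=\zeta(2i\eta)$. The constant term gives $C+k^2=\wp(2i\eta)$.
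\end{proof}

Suppose that $q$ takes a positive value, and let $b$ be its first positive zero. Then $C=\wp(ib)$ and $q'(b)>0$. Put
\[
 S(s)=-i\sigma(is),\qquad Z=S'(b)/S(b),\qquad \Phi(s)=\frac{S(s-b)}{S(s+b)}e^{2Zs}.
\]
The addition formulas give
\begin{equation}\label{eq:Phi}
 q(s)=\frac{S(s+b)S(s-b)}{S(s)^2S(b)^2},\qquad \frac{\Phi'(s)}{\Phi(s)}=\frac{q'(b)}{q(s)}.
\end{equation}
So $\Phi$ is positive and strictly increasing on every real interval where $q>0$. Also $\Phi(-s)=1/\Phi(s)$ and $\log|\Phi|=q'(b)I$.

Hermite's functions
\[
 \psi_\pm(z)=\frac{\sigma(z\pm ib)}{\sigma(z)\sigma(ib)}e^{\mp\zeta(ib)z}
\]
solve $\psi''=Q\psi$, and their Wronskian has modulus $q'(b)$. For $\tau>0$, the positive function
\begin{equation}\label{eq:Y}
 Y_\tau=\frac{\tau|\psi_+|^2+\tau^{-1}|\psi_-|^2}{q'(b)}
\end{equation}
therefore solves \eqref{eq:YY} away from the poles, and its invariant is $Q$.

On a horizontal line without poles, the identity
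\[
 \wp(s)-\wp(t)=-\frac{\sigma(s+t)\sigma(s-t)}{\sigma(s)^2\sigma(t)^2}
\]
gives
\[
 |\psi_\pm|^2=e^{\mp2Z\eta}\left(\frac{S(\eta\pm b)^2}{S(\eta)^2S(b)^2}\mp\frac{S(2\eta\pm b)}{S(\eta)^4S(b)\,(\wp(x)-\wp(i\eta))}\right).
\]
Hence, with a function $Y^0$ that does not depend on $x$,
\begin{equation}\label{eq:separate}
\begin{gathered}
 q'(b)Y_\tau=Y^0(\eta)+\frac{n(2\eta)}{S(\eta)^4S(b)\,(\wp(x)-\wp(i\eta))},\\
 n(s)=\tau^{-1}S(s-b)e^{Zs}-\tau S(s+b)e^{-Zs}.
\end{gathered}
\end{equation}
In particular, if $q(2\eta)>0$, then $Y_\tau$ is constant on the line exactly when $\Phi(2\eta)=\tau^2$.

\begin{proof}[Proof of Proposition~\ref{prop:period}(\ref{part:param})]
Let $u$ be a nonradial solution. By Proposition~\ref{prop:gap} and a translation in $x$, we have $Q=2\wp(z)+C$, where $z=w+i\eta_0$ and $\eta_0$ is real. Put $s_j=2(\eta_0+y_j)$. Lemma~\ref{lem:line} gives $q(s_j)=k_j^2>0$.

Choose $\tau^2=\Phi(s_0)$. Then $Y_\tau$ is constant on $\Gamma_0$. By \eqref{eq:miura} and Lemma~\ref{lem:line}, it has the same Cauchy data there as $Y$. So $Y=Y_\tau$. Since $Y$ is also constant on $\Gamma_1$, we obtain
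\begin{equation}\label{eq:match}
 \Phi(s_0)=\Phi(s_1).
\end{equation}
Thus $q$ is not positive on all of $[s_0,s_1]$. By the shape of $q$, it has a pole $s_*\in(s_0,s_1)$.

The point $is_*$ is then a pole of $\wp$. On the other hand, no pole has imaginary part $s_*/2$, because $Q$ is holomorphic on the strip. This excludes the degenerate case, where $s_*=0$. It also excludes a rhombic lattice, where each purely imaginary period is $2i$ times the imaginary part of another period.

So the lattice is $2T\Z+iH\Z$. After shifting $\eta_0$ by a multiple of $H$, we have $0<\eta_0<\eta_0+h<H$, and then $s_*=H$. Let $A_1<A_2<A_3$ be the half-period values of $\wp-C$. Then $A_1=\max q>0$. Put
\[
 r_0=H-s_0,\qquad r_1=s_1-H.
\]
The first three equations of \eqref{eq:C} hold. By \eqref{eq:Phi}, the ratio $\Phi(s+H)/\Phi(s)$ is constant. Therefore $\Phi(s_1)/\Phi(s_0)=\Phi(r_0)\Phi(r_1)$, and \eqref{eq:match} is the fourth equation.

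Conversely, given a point of $\cC$, set
\begin{equation}\label{eq:choice}
 z=w+\tfrac i2(H-r_0),\qquad \tau^2=\Phi(H-r_0),\qquad u=-2\log Y_\tau(z).
\end{equation}
On the strip we have $0<\eta<H$, so there are no poles. The fourth equation gives \eqref{eq:match}. Hence $u$ is constant on both boundary lines, and Lemma~\ref{lem:line} identifies the values of $e^u$ there as $k_j^2$. The invariant $Q$ determines $A$ and $r_0$. So distinct points of $\cC$ give solutions that are not translates of each other.

It remains to find the minimal period. We claim that $n>0$ on $(s_0,s_1)$. Note that $S>0$ on $(0,H)$ and $S<0$ on $(H,2H)$, and that
\[
 n(s)=\tau^{-1}S(s+b)e^{-Zs}\bigl(\Phi(s)-\tau^2\bigr).
\]
On $(s_0,H-b)$, both $S(s+b)$ and $\Phi-\tau^2$ are positive. On $(H+b,s_1)$, both are negative. On $[H-b,H+b]$, we have $S(s-b)\ge0\ge S(s+b)$, and these two values do not both vanish. This proves the claim.

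By \eqref{eq:separate}, $u$ is even and $2T$-periodic in $x$. It is strictly decreasing on $(0,T)$ for $0<y<h$. Its minimal period is therefore $2T$.
\end{proof}

\subsection{The period has no critical points}
Put $F(t)=\prod_i(A_i-t)$, so that $q'^2=4F(q)$. The real half-period is
\begin{equation}\label{eq:T}
 T=\frac12\int_0^\infty\frac{dt}{\sqrt{t(t+A_3-A_1)(t+A_3-A_2)}}.
\end{equation}
Writing $\p_i=\p/\p A_i$, we read off
\begin{equation}\label{eq:Tsigns}
 \p_2T>\p_1T>0>\p_3T.
\end{equation}

Let $\mu_i$ be the primitive of $1/(A_i-q)$ that vanishes at $0$. The poles of $1/(A_i-q)$ have no residues, so $\mu_i$ is meromorphic. On $(0,H)$, the functions $\mu_2$ and $\mu_3$ are regular and positive, and $\mu_1$ has its only pole at $H/2$. We have
\begin{equation}\label{eq:variation}
 \p_iq=\tfrac12q'\mu_i,\qquad \p_iI=\frac{\mu_i}{2q}-\frac{I+\mu_i}{2A_i}.
\end{equation}
For small $s$, the first identity follows by differentiating $s=\int_{-\infty}^{q(s)}dt/(2\sqrt{F(t)})$. The two sides of the second identity then have the same $s$-derivative and vanish at $0$. Both identities extend by analytic continuation, where for $I$ we pass around the zeros of $q$ and take real parts.

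On the line $\R-iT$, the function $q$ takes its values in $[A_2,A_3]$. We compute the increments of $\log|\Phi|$ and $\mu_1$ over one period along this line. This gives
\begin{equation}\label{eq:periods}
 I(H)=\int_0^H\frac{ds}{q(s-iT)}>0,\qquad \mu_1(H)=\int_0^H\frac{ds}{A_1-q(s-iT)}<0.
\end{equation}
Since $q$ is even and $H$-periodic, we also have $I(H-r)=I(H)-I(r)$ and $\mu_1(H-r)=\mu_1(H)-\mu_1(r)$.

\begin{lemma}\label{lem:regular}
At a point of $\cC$, the linearization of \eqref{eq:C} together with $\dot T=0$ has only the zero solution. Hence $\cC$ is a one-dimensional manifold on which $T$ is a local diffeomorphism.
\end{lemma}

\begin{proof}
By symmetry we may assume $r_0\le r_1$. Both points lie in $(b,H-b)$, where $I$ is increasing. By \eqref{eq:periods},
\[
 I(r_0)=-I(r_1)<I(H)-I(r_1)=I(H-r_1).
\]
So $r_0<H-r_1$, and in particular $r_0<H/2$. Put $M_i=\mu_i(r_0)+\mu_i(r_1)$. Then $M_2,M_3>0$.

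If $r_1<H/2$, then $M_1>M_2$. If $r_1>H/2$, then
\[
 M_1=\mu_1(H)+\mu_1(r_0)-\mu_1(H-r_1)<0,
\]
because $\mu_1$ increases on $(0,H/2)$. If $r_1=H/2$, we set $1/M_1=0$. In all three cases,
\begin{equation}\label{eq:M}
 1/M_1<1/M_2.
\end{equation}

Suppose first that $r_1\ne H/2$. By \eqref{eq:variation}, the first two linearized equations give $\dot r_j=-\frac12\sum_i\mu_i(r_j)\dot A_i$. Put $X_i=M_i\dot A_i$. Using $I(r_0)+I(r_1)=0$, the other two equations become
\begin{equation}\label{eq:linear}
 \sum_iX_i=0,\qquad \sum_iX_i/A_i=0.
\end{equation}

Suppose next that $r_1=H/2$. Then $q'(r_1)=0$ and $q(r_1)=A_1$, so the second linearized equation is $\dot A_1=0$. Define $X_2,X_3$ as before, and define $X_1$ by
\[
 \dot r_1=-\tfrac12X_1-\tfrac12\mu_2(r_1)\dot A_2-\tfrac12\mu_3(r_1)\dot A_3.
\]
We again obtain \eqref{eq:linear}.

In both cases $\dot A_i=X_i/M_i$, and the variation is zero if $X=0$. The solutions of \eqref{eq:linear} are
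\[
 X_i=t\ell_i,\qquad \ell_i=\frac{A_i}{\prod_{l\ne i}(A_i-A_l)},\qquad t\in\R.
\]
Here $\ell_1,\ell_3>0$ and $-\ell_2=\ell_1+\ell_3>\ell_1$. Therefore
\[
 \dot T=t\left(\frac{\ell_1\p_1T}{M_1}+\frac{\ell_2\p_2T}{M_2}+\frac{\ell_3\p_3T}{M_3}\right).
\]
By \eqref{eq:Tsigns} and \eqref{eq:M}, the first two terms in parentheses have a negative sum. The third is negative as well. So $\dot T=0$ forces $t=0$.
\end{proof}

\subsection{Compactness and the degenerate point}
\begin{lemma}\label{lem:bound}
The parameter $A_3$ is bounded on $\cC$, locally uniformly in $\lambda>0$.
\end{lemma}

\begin{proof}
Put $\delta=\frac12\min(k_0^2,k_1^2)$, so that $A_1\ge2\delta$. Consider
\[
 G(r)=q'(b)I(r)-2\sqrt{A_3}\,r.
\]
Since $q'(b)=2\sqrt{A_1A_2A_3}$ and $q\le A_1$, the function $G$ is nondecreasing on $(b,H-b)$. So $G(r_j)$ is at least the value of $G$ at the first point where $q=\delta$. That value is
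\[
 \pv\int_{-\infty}^\delta\sqrt{\frac{F(0)}{F(t)}}\,\frac{dt}t-\int_{-\infty}^\delta\sqrt{\frac{A_3}{F(t)}}\,dt.
\]
The principal value over $(-\delta,\delta)$ is nonnegative, because $F$ decreases there. It follows that
\[
 G(r_j)\ge-\int_\delta^\infty\sqrt{\frac{A_3}{A_3+t}}\,\frac{dt}t-\int_{-\infty}^\delta\sqrt{\frac{A_3}{A_3-t}}\,\frac{dt}{2\delta-t}\ge-c_\delta\log(2+A_3).
\]
By \eqref{eq:C}, $G(r_0)+G(r_1)=-4h\sqrt{A_3}$. Hence $2h\sqrt{A_3}\le c_\delta\log(2+A_3)$, which bounds $A_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:period}(\ref{part:period})]
The equations \eqref{eq:C} also make sense when $0<A_1=A_2<A_3$, with $H=\infty$. We call their solutions there \emph{degenerate points}, and write $\overline\cC$ for the union of $\cC$ with these points.

At a degenerate point, put $\kappa=\sqrt{A_3}$ and $m=2\sqrt{A_3-A_1}$. Then $T=\pi/m$ and
\[
 q(s)=\kappa^2-\frac{m^2}4\coth^2\frac{ms}2,\qquad
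 \Phi(s)=\frac{\kappa-\frac m2\coth\frac{ms}2}{\kappa+\frac m2\coth\frac{ms}2}\,e^{2\kappa s}.
\]
With $p_j=\sqrt{\kappa^2-k_j^2}$, the equation $q(r_j)=k_j^2$ gives
\[
 r_j=\frac2m\artanh\frac m{2p_j},\qquad \log\Phi(r_j)=2\kappa r_j-2\arcosh\frac\kappa{k_j}.
\]
So \eqref{eq:C} is equivalent to
\begin{equation}\label{eq:degenerate}
 \varphi(\kappa)=0,\qquad \sum_j\frac1m\artanh\frac m{2p_j}=h.
\end{equation}
As $m$ runs over $(0,2\min_jp_j)$, the last sum increases strictly from $\frac12\sum_j1/p_j$ to $\infty$. Also $\varphi'(\kappa)=\sum_j1/p_j-2h$. Thus \eqref{eq:degenerate} is solvable exactly when $\varphi$ has a zero with $\varphi'<0$, that is, when $\lambda<\lambda^*$. Its only solution is then $(\kappa_*,m_*)$.

The function $\wp$ depends analytically on its invariants. So the equations \eqref{eq:C} extend analytically across $A_1=A_2$ near the degenerate point. At that point $M_1=M_2>0$ and $M_3>0$. Hence the linearized system \eqref{eq:linear} has rank two, with kernel spanned by $\dot A=(1,-1,0)$. The solutions near this point form a smooth curve transverse to $\{A_1=A_2\}$. Together with Lemma~\ref{lem:regular}, this shows that $\overline\cC$ is a one-dimensional manifold whose boundary is the degenerate point, if there is one.

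Next, every sublevel set of $T$ in $\overline\cC$ is compact. Indeed, $A_1\ge\max_jk_j^2$, $r_j\le2h$, and $A_3$ is bounded by Lemma~\ref{lem:bound}. By \eqref{eq:T}, an upper bound for $T$ keeps $A_3-A_2$ away from zero. The conditions $q(r_j)=k_j^2$ keep $r_j$ away from the poles and zeros of $q$. So every sequence in the sublevel set has a subsequence converging in $\overline\cC$.

It follows that $T$ attains a minimum on each component of $\overline\cC$. By Lemma~\ref{lem:regular}, the minimum is at a degenerate point. Hence $\overline\cC$ is empty for $\lambda\ge\lambda^*$. For $\lambda<\lambda^*$ it is connected and has one boundary point, so it is a half-line. Along this half-line $T$ increases strictly from $\pi/m_*$. It tends to $\infty$ because its sublevel sets are compact.
\end{proof}

\subsection{Proofs of the main results}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
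The solutions of $u''+8e^u=0$ are given by
\begin{equation}\label{eq:radial}
 e^u=\frac{\kappa^2}{\cosh^2(2\kappa(y-y_c))},\qquad \kappa>0,\quad y_c\in\R,
\end{equation}
and their invariant is $Q=-\kappa^2$. Put $k=\max(k_0,k_1)$. The radial solutions with $0\le y_c\le h$ correspond to the zeros of $\varphi$. The others correspond to the zeros $\kappa>k$ of
\[
 \Bigl|\arcosh\frac\kappa{k_0}-\arcosh\frac\kappa{k_1}\Bigr|-2h\kappa.
\]
This function decreases strictly from $\varphi(k)$ to $-\infty$. The function $\varphi$ is strictly concave, has $\varphi'(k+)=\infty$, and tends to $-\infty$. So there are two, one or no radial solutions according as $\max\varphi$ is positive, zero or negative.

As $\lambda$ decreases, $\varphi$ increases. Hence $\kappa_*$ and both numbers $p_j$ increase strictly, and so does $m_*$ by \eqref{eq:degenerate}. As $\lambda\uparrow\lambda^*$, we have $\varphi'(\kappa_*)\to0$, so $m_*\to0$. As $\lambda\downarrow0$, we have $p_j\to\infty$, so $m_*\to\infty$. Thus $\lambda_m$ is well defined, and $\lambda<\lambda_m$ is equivalent to $m<m_*(\lambda)$.

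Proposition~\ref{prop:period} now gives (1) and (2). The formula and the angular monotonicity in (3) were obtained in the proof of its first part. Analytic dependence on $\lambda$ follows from Lemma~\ref{lem:regular} and the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polygon}]
We use the following result of \cite{NS2}. Along a subsequence there is a finite nonempty set $\mathcal B\subset\Omega$ such that $v_n$ is bounded on compact subsets of $\overline\Omega\setminus\mathcal B$, while its supremum on any neighborhood of a point of $\mathcal B$ tends to $\infty$.

If infinitely many $v_n$ were radial, or if their minimal periods tended to zero along a subsequence, then $\mathcal B$ would contain a circle. So after taking a subsequence and applying convergent rotations, we have $v_n=v_{m,\lambda^{(n)}}$ with $m$ fixed.

The set $\mathcal B$ is invariant under rotation by $2\pi/m$, and it contains no arc. By angular monotonicity it lies on the rays $x\in(2\pi/m)\Z$, and $v_n$ tends to $\infty$ along points of these rays that approach any given point of $\mathcal B$.

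On the ray $x=0$ we have $Q=2\wp(i\eta)+\wp(ib)$. This is negative, because on the imaginary axis $\wp$ is at most its smallest half-period value. By \eqref{eq:Q} and \eqref{eq:YY},
\[
 Y_{yy}=2Y_{w\bar w}-2\re Y_{ww}=2\frac{1+|Y_w|^2}Y-2QY>0.
\]
So $Y=e^{-u/2}$ is convex on this ray.

The difference $u-v$ has oscillation bounded independently of $\lambda$. If the ray contained two points of $\mathcal B$, then $Y$ would be larger at a point between them than at points near each of them. This contradicts convexity. Hence each of the $m$ rays contains exactly one point of $\mathcal B$.
\end{proof}

\section{Examples and explicit constraints}\label{sec:examples}

\subsection{The quadratic restriction}
The mean of $Q$ over a period is the same on $\Gamma_0$ and $\Gamma_1$. By \eqref{eq:miura},
\[
 k_0^2+\frac1{2\pi}\int_0^{2\pi}P_0^2\,dx=k_1^2+\frac1{2\pi}\int_0^{2\pi}P_1^2\,dx.
\]
This is the Pohozaev identity for \eqref{eq:gelfand}. It relates only the $L^2$ norms of the two normal derivatives. Lemma~\ref{lem:line} determines these derivatives pointwise, once Proposition~\ref{prop:gap} is known.

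\subsection{The thresholds}
Take the radial solution \eqref{eq:radial} with $\kappa=\kappa_*$, and put $P=u_y/4$. For $0<m<2\kappa_*$, the equation $\phi''+8e^u\phi=m^2\phi$ has the independent solutions $e^{\pm my}(m\pm2P)$. For $m<2\min_jp_j$, a nontrivial combination vanishes at both endpoints exactly when $m=m_*$. So $\lambda_m$ is a value at which this radial solution has a Dirichlet kernel element $\phi(y)\cos mx$.

When $\alpha=-1$, we have $k_0=k_1$, and the thresholds take a simple form:
\[
 \lambda_m=\frac{8\kappa_m^2}{\cosh^2(\kappa_mh)},\qquad\text{where}\quad \kappa_m\tanh(\kappa_mh)=\frac m2\coth\frac{mh}2.
\]
For every $\alpha$, the equations \eqref{eq:degenerate} give $m_*\sim2\kappa_*\sim h^{-1}\log(1/\lambda)$ as $\lambda\to0$. The number of solutions up to rotation is therefore asymptotic to $\log(1/\lambda)/\log(1/a)$.

\subsection{The ends of the branches}
Let $\lambda\uparrow\lambda_m$. By Lemma~\ref{lem:bound} and the compactness argument after it, the parameters of $v_{m,\lambda}$ converge to the degenerate point. Then $H\to\infty$, while $|\eta-H/2|\le h$ on the strip. The half-period formula for $\wp$ gives $Q\to-\kappa_*^2$ uniformly, so $P_0$ stays bounded by \eqref{eq:miura}.

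The equation $Y_{ww}=QY$, its conjugate, and \eqref{eq:YY} determine $Y$ continuously from $Q$, $k_0$ and $P_0(0)$. Hence every limit of these solutions has the constant invariant $-\kappa_*^2$. So $v_{m,\lambda}$ converges to the radial solution with $\kappa=\kappa_*$.

For the other end, take $\alpha=0$. Del Pino, Kowalczyk and Musso \cite{DKM} construct, for every $m$ and all small $\lambda$, solutions that concentrate at exactly $m$ points with mass tending to $8\pi m$. By Corollary~\ref{cor:polygon}, these are rotations of $v_{m,\lambda}$ for small $\lambda$. Thus the $m$th branch runs from the radial solution at $\lambda_m$ to a regular $m$-gon of blowup points. It has no folds, and it meets no other nonradial branch.

\end{document}
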